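# Multiple points of the uniform spanning tree in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a scaling limit of the uniform spanning tree (UST), some points are joined to infinity by more than one path. In the plane these points form the dual trunk. Schramm proved that they never lie on the trunk, and deduced that the trunk is a topological tree. We determine the Hausdorff dimensions of the corresponding sets for the UST on $\mathbb Z^3$.

Almost surely, in every subsequential scaling limit, the points with at least three paths have dimension exactly $2$, and the points of the trunk with at least two paths have dimension exactly $1$. The set of all points with at least two paths has dimension $1+\beta$, where $\beta$ is the growth exponent of loop-erased random walk. The three-dimensional trunk is not a topological tree, and no point has more than nine paths.

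## 1. Introduction

**Scaling limits beyond the plane.** Schramm's paper [Sch00] has two halves. One introduces SLE and leads to the identification, in [LSW04], of the planar scaling limits of loop-erased random walk (LERW) and of the UST. The other describes the topology of every subsequential limit of the planar UST. Its central result is that the trunk does not touch the dual trunk.

In three dimensions there is no Löwner equation and no dual tree, but much is now known about the limit. Kozma [Koz07] proved that LERW converges along dyadic meshes, and Sapozhnikov and Shiraishi [SS18] showed that the limit is a simple path. Angel, Croydon, Hernandez-Torres and Shiraishi [ACHS21] constructed the limit of the whole tree. An intrinsic characterization of the LERW limit, and its covariance under inversion, appear in [Cai26] and [CLS26].

Quantitative statements about this limit are usually expressed through the growth exponent $\beta$ of LERW; see [Shi18], [LS19], [LLS26]. It satisfies $1<\beta\le 5/3$ [Law99], and simulations give $\beta\approx1.624$ [Wil10]. No formula for it is known.

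We take up the second half of [Sch00] in three dimensions. The planar structure theorem turns out to fail, and two of the dimensions that describe the limit can be computed exactly without knowing $\beta$.

**The tree and its scaling limit.** The UST on $\delta\mathbb Z^3$ is a.s. a single tree with one end [Pem91]. Thus each vertex $z$ has a unique infinite simple path $\gamma_z$ in the tree, its **branch**. Let $\mathbb S^3=\mathbb R^3\cup\{\infty\}$, with a spherical metric that is dominated by the Euclidean one. Let $\mathcal H(X)$ be the Hausdorff space of nonempty compact subsets of $X$.

Let $\mathfrak T_\delta$ be the closure of the set of pairs $(z,\gamma_z\cup\{\infty\})$. It is a random point of the compact space $\mathcal H(\mathbb S^3\times\mathcal H(\mathbb S^3))$. A **subsequential scaling limit** $\mathfrak T$ is a limit in law of $\mathfrak T_\delta$ along a sequence $\delta\to0$. This is Schramm's paths ensemble with one endpoint fixed at infinity.

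Define the **multiplicity** of $x\in\mathbb R^3$ and the **trunk** by
$$
m(x):=\#\{\omega:(x,\omega)\in\mathfrak T\},\qquad
\mathsf{trunk}:=\bigcup_{(x,\omega)\in\mathfrak T}\bigl(\omega\setminus\{x,\infty\}\bigr).
$$
In the plane, $\{m\ge2\}$ is the dual trunk, $\{m\ge3\}$ is countable, $m\le3$ everywhere, and $m=1$ on the trunk ([Sch00]; see also [BCK17]).

**Theorem 1.1.** *Let $\mathfrak T$ be a subsequential scaling limit of the UST on $\mathbb Z^3$. Almost surely, for every nonempty open $O\subset\mathbb R^3$,*

1. $\dim\{x\in O:m(x)\ge3\}=2$;
2. $\dim\{x\in O\cap\mathsf{trunk}:m(x)\ge2\}=1$;
3. $\dim\{x\in O:m(x)\ge2\}=1+\beta$.

*Moreover, a.s. $\dim\{m\ge4\}<2$, and $m(x)\le9$ for every $x\in\mathbb R^3$.*

Here $\dim$ denotes Hausdorff dimension. As in [Sch00], a **topological tree** is a metric space that is uniquely and locally arcwise connected.

**Theorem 1.2.** *Almost surely, the trunk is not a topological tree.*

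This is consistent with [ACHS21], where the limit is an abstract real tree together with a map into $\mathbb R^3$. That map sends some ends of the tree onto the trunk.

**Where the exponents come from.** Colour the roots of a random spanning forest with three colours, and give each vertex the colour of its root. If all three colours meet at a vertex, then adding two edges there produces a tripod joining three roots. The natural weight of a subgraph depends only on its vertex set. So the expected number of such contacts equals the total weight of tripods.

A tripod consists of a path between two roots and a path from the third root to the first path. Each contributes an effective conductance, which has order $\delta^{-1}$ in three dimensions. This suggests $\delta^{-2}$ triple contacts. The same reasoning suggests $\delta^{-1}$ contacts with the trunk, and $\delta^{-1}\delta^{-\beta}$ double contacts.

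Such counts do not by themselves determine the continuum picture. In the plane the expected number of trunk contacts has order one, yet none survives in the limit. We need two further arguments.

- A surgery converts three arms that merely come close to each other into a tripod. It needs no separation estimate for the arms, and it gives the upper bound in part 1 (Section 4).
- We apply the counting identity again after conditioning on one contact. This shows that contacts do not cluster, and gives the lower bounds (Sections 6 and 7).

**Earlier ideas used here.** Passing between trees and forests by adding or deleting an edge is classical; it was used to compute planar exponents in [MDM92]. Kenyon studied the planar tripod point in [Ken00]. Lawler's proof of $\beta\le5/3$ rests on an exact estimate for the third moment of an escape probability [Law99], and our tripod count is a forest version of that computation.

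Section 3 adapts Schramm's finiteness theorem, as was also done in [ACHS21]. Bounds on multiplicities through multiple crossings go back to [ABNW99]. The deep inputs are the hitting estimates of [Koz07], [SS18] and the growth estimates of [Shi18], [LS19]. To our knowledge, the three dimensions in Theorem 1.1 have not been determined before.

We do not determine $\beta$, the dimension of $\{m\ge4\}$, or the true maximum of $m$.

## 2. Some background and terminology

**Conventions.** All discrete paths lie in $\delta\mathbb Z^3$. We write $B(x,r)$ for a closed Euclidean ball and for the set of vertices in it. For $\rho\ge\delta$, the net $\mathcal N(\rho)$ is the sublattice of spacing $\delta\lfloor\rho/\delta\rfloor$. Every vertex is within $\rho$ of it. Put $\alpha:=2-\beta\in(0,1)$.

Constants $c,C$ may depend on fixed parameters, such as a small exponent $\theta$, but never on $\delta$. An event is **overwhelming at scale $\rho$** if, for every $L$, its complement has probability at most $C_L\rho^L$, uniformly in $\delta\le\rho$. SRW means simple random walk, and $\mathsf{LE}$ is chronological loop-erasure. Standard estimates for SRW can be found in [LL10].

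**Wilson's algorithm and domination.** Let $R$ be a set of vertices, the **roots**. The forest $F_R$ is generated by Wilson's algorithm [Wil96], [BLPS01]. Each walk is stopped when it hits $R$ or an earlier branch, and runs forever if it hits neither. The UST is $F_\emptyset$. Given finitely many branches with union $\varphi$, the rest of the forest is $F_{R\cup\varphi}$.

If $R$ is disjoint from a ball $B$, then $F_R$ restricted to $B$ stochastically dominates $F_{B^c}$ restricted to $B$ [BLPS01]. In particular, given vertices are most likely to be unconnected inside $B$ under $F_{B^c}$, the **wired** forest of $B$.

**Weights, bridges and tripods.** Let $G_R$ be the Green function of SRW killed on $R$. If a finite graph $H$ has non-root vertices $v_1,\dots,v_n$, its **weight** is
$$
w_R(H):=6^{-n}\det\bigl(G_R(v_i,v_j)\bigr)_{i,j}
=\prod_{j=1}^n\tfrac16\,G_{R\cup\{v_1,\dots,v_{j-1}\}}(v_j,v_j).
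$$
The weight depends only on the vertex set. The product formula gives
$$
w_R(H\cup H')=w_R(H)\,w_{R\cup H}(H')\le w_R(H)\,w_R(H'),\tag{2.1}
$$
where the inequality holds if $H$ and $H'$ share no non-root vertex.

Let $\zeta$ be a simple path from a vertex to $R$, with no other vertex in $R$. The sum of $6^{-\text{length}}$ over walks that meet $R$ only at their root end and have loop-erasure $\zeta$ equals $w_R(\zeta)$. This holds for either orientation of $\zeta$ [LL10, Chapter 9]. Confining the walks to a set $\Omega$ replaces $R$ by $R\cup\Omega^c$. If $\varphi$ is a finite union of compatible branches ending in $R$, then
$$
\mathbf P[\varphi\subset F_R]=w_R(\varphi).\tag{2.2}
$$

Give a path of $n$ steps the **mass** $6^{1-n}$. Reversal preserves mass, and continuing a family of paths by a stopped SRW does not increase its total mass.

An **excursion** is a path whose two ends, and no other vertices, lie in $R$. A **bridge** is an excursion whose interior vertices are distinct. Erasing the loops in the interior of an excursion carries mass to the weight $w_R$ on bridges. A **tripod** consists of a centre outside $R$ and three simple arms from the centre to $R$, which share no other non-root vertex.

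We use the following capacity bound. If $\rho\ge\delta$ and $A\subset B(y,\rho)$, then
$$
\text{mass}\{\text{paths from $A$ that leave $B(y,2\rho)$ before returning to $A$, stopped on leaving}\}\le C\rho/\delta.\tag{2.3}
$$
For $A=B(y,\rho)$ this mass is also at least $c\rho/\delta$. The factor $2$ may be replaced by any fixed factor greater than $1$.

**Lemma 2.1.** *Suppose that $R\cap B(y,2\rho)=\emptyset$. The excursions that meet $B(y,\rho)$ have mass at most $C\rho/\delta$. For each bridge $\eta$, the tripods with centre in $B(y,\rho)$ that have $\eta$ as the union of two arms have weight at most $Cw_R(\eta)\rho/\delta$. Hence all tripods with centre in $B(y,\rho)$ have weight at most $C(\rho/\delta)^2$.*

*Proof.* Cut an excursion at its first visit to $B(y,\rho)$, reverse the first part, and apply (2.3). The third arm of a tripod is a bridge for the roots $R\cup\eta$, from $R$ to $\eta\cap B(y,\rho)$. The same argument bounds the weight of these bridges, and (2.1) finishes the proof. ∎

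**Estimates for LERW.** The next statement combines [Koz07, Lemma 4.6] and [SS18, Lemmas 3.2 and 3.3]. There the second walk starts at $v$; Harnack's inequality extends the bound to $B(v,s/2)$. The case $T=\infty$ follows by transience.

**Theorem 2.2.** *For every $L$ there are $\chi,C>0$ with the following property. Let $S$ be SRW from $z$, let $4\delta\le s<r$, and let $v$ be a vertex with $v=z$ or $|v-z|>r$. Outside an event of probability $C(s/r)^L$, the following holds for all $T\le\infty$. If $\lambda=\mathsf{LE}(S[0,T])$ meets $B(v,s)$ and is not contained in $B(v,r)$, then SRW from any vertex of $B(v,s/2)$ leaves $B(v,r)$ without hitting $\lambda\cap(B(v,r)\setminus B(v,s))$ with probability at most $C(s/r)^\chi$.*

The following estimates are proved in [Shi18], with the exact powers supplied by [LS19].

**Theorem 2.3.** *Let $\delta\le s\le r$.*

(i) *Run two independent SRWs from $z$ until they leave $B(z,r)$. The second avoids the part of the loop-erasure of the first that follows its last visit to $B(z,s)$ with probability at most $C(s/r)^\alpha$.*

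(ii) *Let $\ell(r)$ be the number of steps that an infinite LERW from $z$ takes to leave $B(z,r)$. For $t\ge1$,*
$$\mathbf P\bigl[t^{-1}\le \ell(r)(\delta/r)^\beta\le t\bigr]\ge1-C\exp(-t^c).$$

Suppose that $R\cap B(z,\rho)=\emptyset$. Domination, Wilson's algorithm, Harnack's inequality and (i) give
$$
\mathbf P[z,z'\text{ are not joined by $F_R$ inside }B(z,\rho)]\le C(|z-z'|/\rho)^\alpha.\tag{2.4}
$$
(The two walks leave the ball at the same vertex with probability $O(\delta^2/\rho^2)$, which is negligible here.)

We also need a standard comparison; compare [Mas09].

**Lemma 2.4.** *If $R\cap B(z,1)=\emptyset$, then the law of the branch of $z$ in $F_R$, stopped on leaving $B(z,1/2)$, is at most $C$ times the corresponding law for $R=\emptyset$.*

*Proof.* An initial segment $\zeta$ has probability $6w_R(\zeta)\,\mathrm{Esc}_R(\zeta)$. Here $\mathrm{Esc}_R(\zeta)$ is the probability that SRW from the tip of $\zeta$, stopped on $R$, does not return to $\zeta$. We have $w_R\le w_\emptyset$. Also $\mathrm{Esc}_R\le C\,\mathrm{Esc}_\emptyset$, because a walk that has left $B(z,1)$ never returns to $\zeta$ with probability at least $c$. ∎

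## 3. Finiteness

A vertex set $\lambda$ is **$(\rho,\theta)$-hittable** in $U$ if, from every vertex $v\in U$ within distance $\rho$ of $\lambda$, SRW hits $\lambda$ before leaving $B(v,\rho^{1-\theta})$ with probability at least $1/2$.

**Lemma 3.1.** *Fix $\theta\in(0,1)$ and $\Lambda>0$, and let $S$ be SRW from $z$. With overwhelming probability at scale $\rho$, every $\mathsf{LE}(S[0,T])$, $T\le\infty$, that leaves $B(z,\rho^{1-\theta})$ is $(\rho,\theta)$-hittable in $B(z,\Lambda)$.*

*Proof.* We may assume that $\rho$ is small. Put $\rho':=\rho^{1-\theta/2}$. For $|v-z|\le2\rho'$, apply Theorem 2.2 with centre $z$ and radii $4\rho'$, $\rho^{1-\theta}/2$. For other $v$, apply it with radii $4\rho$, $\rho'$ and a centre in $\mathcal N(\rho)$ within $\rho$ of $v$. There are $O(\rho^{-3})$ centres, the ratio of the radii is at most $8\rho^{\theta/2}$, and $L$ is arbitrary. ∎

**Theorem 3.2 (Finiteness).** *Fix $\theta\in(0,1)$, and suppose that $R\cap B(y,1/4)=\emptyset$. With overwhelming probability at scale $\epsilon$, the following holds in $F_R$. The branch of every vertex in $B(y,\epsilon)$ meets, before leaving $B(y,\epsilon^{1-\theta})$, the branch of some point of $\mathcal N(\epsilon)\cap B(y,\epsilon^{1-\theta})$.*

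*Proof.* Assume that $\epsilon$ is small. Put $\epsilon_j:=2^{-j}\epsilon$ and $a_j:=\epsilon_j^{1-\theta/2}$, and let $J$ satisfy $\delta\le\epsilon_J<2\delta$. For $j\le J$ let
$$N_j:=\mathcal N(\epsilon_j)\cap B\Bigl(y,\ \epsilon+2\sum_{i\ge j}a_i\Bigr).$$
Then $N_0\subset B(y,\epsilon^{1-\theta})$, and $N_J$ contains every vertex of $B(y,\epsilon)$. Let $U_j$ be the union of the branches from $N_0\cup\dots\cup N_j$.

By Lemma 3.1, all branches from $N_j$ are $(\epsilon_j,\theta/4)$-hittable in $B(y,1)$ with overwhelming probability at scale $\epsilon_j$. Condition on such a $U_j$. Every vertex within $a_j$ of $N_{j+1}$ is within $\epsilon_j$ of $N_j$. By the strong Markov property, SRW from a point of $N_{j+1}$ therefore travels distance $a_j$ without hitting $U_j$ with probability at most $C\exp(-c\epsilon_j^{-\theta/4})$.

Sum over these points and over $j$. With overwhelming probability at scale $\epsilon$, for every $j<J$, each branch from $N_{j+1}$ has diameter at most $2a_j$ up to its first point in $U_j$. A branch from $B(y,\epsilon)$ then reaches $U_0$ within distance $2\sum_j a_j\le\epsilon^{1-\theta}-\epsilon$ of its starting point. ∎

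## 4. Disjoint arms

Let $\mathcal A_k(y,\epsilon,\rho)$ be the event that $B(y,\epsilon)$ contains $k$ vertices, no two of which are joined by the forest inside $B(y,\rho)$.

**Proposition 4.1.** *There is a $c_0>0$ such that, for every $\theta>0$, every vertex $y$ and $\delta\le\epsilon\le\rho$, the UST satisfies*
$$
\mathbf P[\mathcal A_k(y,\epsilon,\rho)]\le C(\epsilon/\rho)^{\xi_k},
$$
*with $\xi_2=\alpha-\theta$, $\xi_3=1-\theta$, $\xi_4=1+c_0$ and $\xi_{10}=3+c_0$.*

The surgery needs a supply of short bridges.

**Lemma 4.2.** *Let $\delta\le a\le b$. Suppose that the roots in $B(y,2b)$ are split into two sets $A,A'$. Suppose also that SRW from any vertex of $B(y,a)$ hits $A$ before leaving $B(y,b)$ with probability at least $1/2$, and that the same holds for $A'$. Then the bridges from $A$ to $A'$ inside $B(y,2b)$ have weight at least $ca^2/(b\delta)$.*

*Proof.* Start SRW at a uniform vertex of $B(y,a)$. Let it pass through the roots, and kill it on leaving $B(y,2b)$. With probability at least $ca/b$ it hits $A$, then returns to $B(y,a)$, and then hits $A'$. On this event it contains an excursion from $A$ to $A'$.

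The expected number of visits to any one vertex is at most $C\delta/a$. So the expected number of such excursions is at most $C\delta/a$ times their total mass. Comparing the two bounds proves the lemma. ∎

*Proof of Proposition 4.1.* By scaling and domination, it suffices to bound the probability $p_k(\epsilon)$ of $\mathcal A_k(0,\epsilon,1)$ in the wired forest of $B(0,1)$. Take $\theta$ and $\epsilon$ small, and put $a:=\epsilon^{1-\theta}$. By Theorem 3.2, up to a negligible error, this event forces $k$ of the $O(\epsilon^{-3\theta})$ points of $\mathcal N(\epsilon)\cap B(0,a)$ to have disjoint branches. Here and below, disjointness is required outside the roots.

For $k=2$, (2.4) gives $p_2(\epsilon)\le C\epsilon^{-6\theta}a^\alpha$.

For $k=3$, work with the roots $R:=B(0,1/2)^c$. By translation invariance and domination, for each $y\in\mathcal N(\epsilon)\cap B(0,1/8)$,
$$
p_3(\epsilon)\le\mathbf P[\text{three vertices of $B(y,\epsilon)$ have disjoint branches in }F_R].\tag{4.1}
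$$
Fix such a $y$ and three points $z_1,z_2,z_3\in\mathcal N(\epsilon)\cap B(y,a)$. Let $q(y,z_1,z_2,z_3)$ be the probability that their branches are disjoint and $(2a,\theta)$-hittable in $B(0,1)$. Let $\varphi=\varphi_1\cup\varphi_2\cup\varphi_3$ be any such triple of branches. Put $b:=3a^{1-\theta}$, so that $a^2/b\ge\epsilon/3$.

We join the three branches inside $B(y,2b)$ in two steps. First add a bridge $\psi_1$, for the roots $R\cup\varphi$, from $\varphi_1$ to $\varphi_2\cup\varphi_3$. Then add a bridge $\psi_2$, for the roots $R\cup\varphi\cup\psi_1$, from the branch not yet joined to the rest of $\varphi\cup\psi_1$. Lemma 4.2 applies at both steps. By (2.1), the resulting graphs $H=\varphi\cup\psi_1\cup\psi_2$ have total weight at least $c(\epsilon/\delta)^2w_R(\varphi)$.

Regard the three root ends of $H$ as distinct vertices. Then $H$ is a tree, and it arises from boundedly many triples $(\varphi,\psi_1,\psi_2)$. Its root ends span a tripod $\tau$. Every vertex of degree at least three in $H$ is an endpoint of $\psi_1$ or $\psi_2$, so the centre of $\tau$ lies in $B(y,2b)$.

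The rest of $H$ consists of the paths from $z_1,z_2,z_3$ to $\tau$. For fixed $\tau$, these are possible values of the three branches in $F_{R\cup\tau}$. By (2.2), their $w_{R\cup\tau}$-weights sum to at most one. Summing over $\varphi$, we obtain
$$
(\epsilon/\delta)^2\,q(y,z_1,z_2,z_3)\le C\,w_R\{\text{tripods with centre in }B(y,2b)\}.
$$

Now sum over the $O(\epsilon^{-9\theta})$ triples and over $y$. Each centre is counted for $O(\epsilon^{-6\theta})$ values of $y$. By Lemma 2.1, the tripods with centre in $B(0,1/4)$ have weight $O(\delta^{-2})$. Together with (4.1), Lemma 3.1 and Theorem 3.2, this gives
$$\epsilon^{-3}p_3(\epsilon)\le C\epsilon^{-2-15\theta}.$$
Since $\theta$ is arbitrary, the bounds for $k=2,3$ follow.

Finally, let $k=3j+1$ with $j\in\{1,3\}$, and fix $z_1,\dots,z_k\in B(0,a)$. By (2.2) and the inequality in (2.1), the first $3j$ branches are disjoint with probability at most $p_3(a)^j$.

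Apply Theorem 2.2 to the branch of $z_1$, with $L=10$ and radii $8a$, $1/2$. Outside an event of probability $Ca^{10}$, the last walk avoids that branch with conditional probability at most $Ca^\chi$. We may take $\chi\le1$, and $\chi$ does not depend on $\theta$. Hence
$$
p_k(\epsilon)\le C\epsilon^{-3k\theta}\bigl(a^{j(1-\theta)+\chi}+a^{10}\bigr)\le C\epsilon^{j+\chi/2}
$$
for small $\theta$. ∎

## 5. Exposed points of the trunk

Fix $d\in(0,1)$ and $\Lambda>0$. Let $X_\epsilon$ be the number of $y\in\mathcal N(\epsilon/2)\cap B(0,\Lambda)$ such that $B(y,\epsilon)$ contains both

- a vertex that lies on the branch of a vertex at distance more than $d$ from it, and
- two vertices whose branches are at Hausdorff distance more than $d$.

**Proposition 5.1.** *For every $\theta>0$ and $\delta\le\epsilon/2$, the UST satisfies $\mathbf E X_\epsilon\le C\epsilon^{-1-\theta}$.*

Again put $a:=\epsilon^{1-\theta}$.

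**Lemma 5.2.** *Let $r\ge16a$, and let $\gamma$ be $(3a,\theta)$-hittable in $B(y',r)$. Let $u(z)$ be the probability that SRW from $z$ leaves $B(y',r/2)$ before hitting $\gamma$. Then*
$$\sum_z u(z)\le Cr\epsilon^{-1-4\theta},$$
*where the sum is over $z\in\mathcal N(\epsilon)\cap B(y',r/4)$ within distance $2a$ of $\gamma$.*

*Proof.* Let $W$ be the set of vertices of $B(y',r/3)$ within distance $3a$ of $\gamma$. From any point of $W$, SRW hits $\gamma$ before travelling distance $(3a)^{1-\theta}$ with probability at least $1/2$. So from any starting point, it visits $W$ at most $C(a^{1-\theta}/\delta)^2$ times in expectation before hitting $\gamma$.

Reverse the paths counted in $\sum_{v\in W}u(v)$, and cut them at their first visit to $B(y',r/3)$. By (2.3),
$$\sum_{v\in W}u(v)\le C(r/\delta)(a^{1-\theta}/\delta)^2.$$
The function $u$ is nonnegative and subharmonic in $B(y',r/2)$. Thus $u(z)\le C(\delta/\epsilon)^3\sum_{v\in B(z,\epsilon)}u(v)$, and we sum over $z$. ∎

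*Proof of Proposition 5.1.* Take $\theta$ and $\epsilon$ small. Since $X_\epsilon\le C\epsilon^{-3}$, we may discard the complements of overwhelming events.

Apply Theorem 3.2 at scale $\epsilon^\theta$ around each point of $\mathcal N(\epsilon^\theta)\cap B(0,\Lambda+2)$. Suppose that a vertex $v\in B(0,\Lambda+1)$ lies on the branch of a vertex at distance more than $d$. Take an earlier vertex of this branch at distance about $d/2$ from $v$. Its branch merges into the branch of a net point before reaching $v$. So $v$ lies on $\gamma_q$ for one of $O(\epsilon^{-3\theta})$ fixed points $q$.

Fix $q$, put $\gamma:=\gamma_q$, and consider only those $y$ for which $B(y,\epsilon)$ meets $\gamma$. By Lemma 3.1, we may assume that $\gamma$ is $(3a,\theta)$-hittable in $B(0,\Lambda+2)$.

Let $r$ range over the powers of two in $[16a,d/100]$, with extreme values $r_-$ and $r_+$. Call $y$ **$r$-exposed** if some branch from $B(y,\epsilon)$ leaves $B(y,r)$ before meeting $\gamma$. Call a ball **revisited** if a subpath of $\gamma$ of diameter at least $d/4$ has both ends in it.

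If a counted point $y$ is not $r$-exposed, then its two distant branches both join $\gamma$ inside $B(y,r)$. The part of $\gamma$ between the two junctions must have diameter at least $d/4$, so $B(y,r)$ is revisited. Every counted $y$ therefore satisfies one of the following:

1. $y$ is $r_+$-exposed;
2. for some $r$, the point $y$ is $r$-exposed and $B(y,2r)$ is revisited;
3. $B(y,r_-)$ is revisited.

The walk generating $\gamma$ hits $B(y',3r)$ with probability at most $Cr/(r+|y'-q|)$. It returns there from distance $d/8$ with probability at most $Cr$. So the expected number of $y'\in\mathcal N(r/8)\cap B(0,\Lambda+1)$ for which $B(y',3r)$ is revisited is at most $C/r$. In particular, case 3 contributes at most $C\epsilon^{-1-3\theta}$.

Suppose that $y\in B(y',r/8)$ is $r$-exposed. By Theorem 3.2, the exposed branch merges, inside $B(y,a)$, with $\gamma_z$ for some $z\in\mathcal N(\epsilon)\cap B(y,a)$. A branch that has met $\gamma$ stays in $\gamma$. Hence $\gamma_z$ also leaves $B(y',r/2)$ before meeting $\gamma$. Given $\gamma$, this has probability at most $u(z)$.

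Each $z$ serves $O(\epsilon^{-3\theta})$ points $y$. By Lemma 5.2, the conditional expected number of such $y$ in $B(y',r/8)$ is at most $Cr\epsilon^{-1-7\theta}$. Thus case 1, and case 2 for each $r$, contribute at most $C\epsilon^{-1-7\theta}$. Summing over $r$ and $q$ gives $\mathbf EX_\epsilon\le C\epsilon^{-1-11\theta}$. ∎

## 6. Building contacts

Let $e_1,e_2,e_3$ be the coordinate vectors, and let $\mathcal C_i$ be the cone of half-angle $\pi/8$ around $e_i$. Let $z_i$ be a vertex closest to $2e_i$. A vertex of $B(0,5/2)$ has **direction $i$** if its branch in the UST meets the shell $B(0,4)\setminus B(0,5/2)$ only inside $\mathcal C_i$.

For $D\in\{2,1,1+\beta\}$, a vertex $x\in B(0,5/2)$ is a **$D$-witness** under the following condition.

- $D=2$: each of the directions $1,2,3$ occurs among $x$ and its neighbours.
- $D=1$: $x\in\gamma_{z_1}$, $x$ has direction $1$, and a neighbour of $x$ has direction $2$.
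- $D=1+\beta$: the directions $1$ and $2$ both occur among $x$ and its neighbours.

**Proposition 6.1.** *For each such $D$ and each $s\in(0,D)$ there is a $c>0$ with the following property, for all small $\delta$. Condition on finitely many branches of the UST, and suppose that their union $R_0$ avoids $B(0,8)$. With conditional probability at least $c$, the $D$-witnesses carry a measure $\nu$ with*
$$
\nu(\mathbb R^3)\ge c,\qquad\iint(\delta+|x-x'|)^{-s}\,d\nu(x)\,d\nu(x')\le1/c.\tag{6.1}
$$

The proof occupies this section and the next. Fix $\theta>0$ with $s<D-4\theta$.

**Three fresh branches.** Continue Wilson's algorithm from $z_1,z_2,z_3$, using independent walks $S^1,S^2,S^3$. Call the added paths $\lambda^1,\lambda^2,\lambda^3$. With probability bounded below, the following hold for each $i$:

- all visits of $S^i$ to $B(0,8)$ lie in $\mathcal C_i\setminus B(0,7/4)$;
- after first leaving $B(0,8)$, the walk $S^i$ never visits $B(0,4)$;
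- $\lambda^i$ is $(\rho,\theta)$-hittable in $B(0,3)$ for every dyadic $\rho\in[\delta,\rho_0]$.

Indeed, the first two conditions have probability at least an absolute constant. By Lemma 3.1, a small fixed $\rho_0$ makes the third fail with much smaller probability. Condition on such an outcome, and put
$$R:=R_0\cup\lambda^1\cup\lambda^2\cup\lambda^3,\qquad R_i:=\lambda^i\cap B(0,5/2).$$
The remaining edges form $F_R$, and $R\cap B(0,7/4)=\emptyset$. The path $\lambda^i$ can join an earlier branch only outside $B(0,8)$, and from there that branch never enters $B(0,4)$. Therefore:
$$
\text{a vertex whose branch in $F_R$ stays in $B(0,5/2)$ and ends in $R_i$ has direction $i$.}\tag{6.2}
$$

**Lemma 6.2.** *There is a family $\mathcal G$ of bridges from $R_1$ to $R_2$ inside $B(0,5/2)$, of total weight at least $c/\delta$, such that each $\eta\in\mathcal G$ has these properties.*

(i) *It has at least $c\delta^{-\beta}$ edges in $B(0,1)$.*

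(ii) *The tripods obtained by adding an arm from $\eta\cap B(0,1)$ to $R_3$, inside $B(0,5/2)$, have total weight at least $cw_R(\eta)/\delta$.*

*Proof.* Let $r_0$ be a small constant, to be chosen, and put
$$\Omega_i:=B(0,2r_0)\cup\bigl(\mathcal C_i\cap B(0,7/4)\bigr)\cup B(2e_i,1/2).$$
These sets lie in $B(0,5/2)$, and any two of them intersect in $B(0,2r_0)$. The roots in $\Omega_i$ belong to $R_i$.

Start SRW at a vertex $v\in B(0,r_0)$ and stop it on $R$. With probability at least $cr_0^{C_0}$ it stays in $\Omega_1$, ends in $R_1$, and does not return to $B(0,2r_0)$ after leaving $B(0,4r_0)$. To see this, guide the walk through $O(\log(1/r_0))$ scales along the cone until it is close to $z_1$, and then use hittability. The constants $c,C_0$ do not depend on $r_0$.

Let $\zeta$ be the loop-erasure of this walk. Call $\zeta$ **good** if

(a) it does not return to $B(0,2r_0)$ after leaving $B(0,4r_0)$;

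(b) SRW from any vertex of $B(0,r_0)$ hits $\zeta\setminus B(v,8r_0)$ before leaving $B(v,1/2)$ with probability at least $1/2$;

(c) it takes at least $r_0^{\beta/2}\delta^{-\beta}$ steps between its first exits from $B(v,8r_0)$ and $B(v,1/2)$.

Property (a) holds on the event just described. By Theorem 2.2, (b) fails with probability at most $Cr_0^{C_0+1}$ when $r_0$ is small. By Theorem 2.3(ii) and Lemma 2.4, (c) fails with probability at most $C\exp(-r_0^{-c})$. Fix $r_0$ so small that, with probability bounded below, the walk stays in $\Omega_1$ and $\zeta$ is good.

The formula for loop-erasures in Section 2 does not depend on orientation. So the sum of $6^{-\text{length}}$ is also bounded below over walks $\omega_1\subset\Omega_1$ from $R_1$ to $v$, meeting $R$ only at the start, whose loop-erasure is the reversal of a good $\zeta$.

For $i=2,3$, let $\mathcal P_i$ be the set of paths in $\Omega_i$ that start in $B(0,r_0)$, never return to it, and end at their first visit to $R$. The lower bound in (2.3), followed by the same guiding argument, shows that $\mathcal P_i$ has mass at least $c/\delta$.

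Concatenate $\omega_1$ with a path $\omega_2\in\mathcal P_2$ that starts at $v$. The result determines $\omega_1$ and $\omega_2$, since $v$ is its last vertex in $B(0,r_0)$. These excursions thus have total mass at least $c/\delta$. Let $\mathcal G$ be the set of their loop-erasures.

The path $\omega_2$ can meet $\zeta$ only in $B(0,2r_0)$. By (a), $\eta=\mathsf{LE}(\omega_1\omega_2)$ contains all of $\zeta$ after its first exit from $B(0,4r_0)$. So (c) gives (i).

For (ii), reverse a path of $\mathcal P_3$ and continue it by SRW until it leaves $B(v,1/2)$. By (b), the continuation hits $\eta$ with probability at least $1/2$. Stop the whole path at its first visit to $\eta$. Since $\eta\subset\Omega_1\cup\Omega_2$, this visit lies in $B(0,2r_0)\cup B(v,1/2)\subset B(0,1)$. The stopped paths are excursions for the roots $R\cup\eta$, of total mass at least $c/\delta$. Now apply (2.1). ∎

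## 7. Contacts do not cluster

We keep the roots $R$ of Section 6. For a bridge $\eta$, put $h_\eta(v):=\delta+\min\{\operatorname{dist}(v,\eta),1/8\}$. Call $\eta$ **$M$-thin** if
$$
\delta^3\sum_{v\in B(x,r)}\frac1{h_\eta(v)}\le Mr^{2-\theta}
\qquad\text{for all }x\in B(0,1),\ r\in[\delta,1/4].\tag{7.1}
$$

**Lemma 7.1.** *The bridges that meet $B(0,3/2)$ and are not $M$-thin have weight $o(1)/\delta$, where $o(1)\to0$ as $M\to\infty$, uniformly in $\delta$ and $R$.*

*Proof.* We first show that there is a $c_1>0$ such that, for $y\in B(0,4/3)$ and $\delta\le\rho\le1/100$,
$$
w_R\{\eta:\eta\text{ meets }B(y,3\rho)\}\le C\rho^{1+c_1}/\delta.\tag{7.2}
$$
By Lemma 2.1 we may assume that $\rho$ is small. Cut an excursion at its last vertex $v$ in $B:=B(y,3\rho)$, and call the parts $\omega_1,\omega_2$. Let $\zeta$ be the reversal of $\mathsf{LE}(\omega_1)$. When paths $\omega_1$ are weighted by $6^{-\text{length}}$, $\zeta$ is distributed as a LERW from $v$ to $R$.

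If the erased excursion meets $B$, then $\omega_2$ avoids the part of $\zeta$ that follows its last visit to $B$. Outside an event of probability $C\rho^{1/2}$, the path $\zeta$ does not return to $B$ after leaving $B(v,\rho^{1/2})$, and it satisfies the conclusion of Theorem 2.2 with $L=2$ and radii $\rho^{1/2}$, $\rho^{1/4}$. In that case, once $\omega_2$ has left $B(y,6\rho)$, it avoids the relevant part of $\zeta$ with probability at most $C\rho^{\chi/4}$. Summed over $v$, the mass of the ways to leave $B(y,6\rho)$ without returning to $B$ is at most $C\rho/\delta$. This proves (7.2).

Let $n(x,r,\rho)$ count the points $y\in\mathcal N(\rho)\cap B(x,4r)\cap B(0,4/3)$ for which $\eta$ meets $B(y,3\rho)$. Group the vertices in (7.1) according to their distance from $\eta$. It then suffices to prove, outside a set of small weight, that
$$
\sum_\rho\rho^2\,n(x,r,\rho)\le CMr^{2-\theta}.\tag{7.3}
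$$
Here $r$ is dyadic, $x\in\mathcal N(r)\cap B(0,2)$, and $\rho$ runs over dyadic numbers in $[\delta,\min\{r,1/100\}]$. Put $K:=4/c_1$.

*Scales $\rho<r^K$.* Let $n(\rho)$ be the same count over all of $\mathcal N(\rho)\cap B(0,4/3)$. By (7.2), the integral of $\sum_\rho\rho^{2-c_1/2}n(\rho)$ with respect to $w_R$ is at most $C/\delta$. So this sum is at most $M$ outside a set of weight $C/(M\delta)$. These scales then contribute at most $Mr^2$ to (7.3).

*Scales $\rho\ge r^K$.* The excursions that meet $B(0,3/2)$ have mass at most $C/\delta$, and after the first visit they continue as SRW. From any starting point, SRW visits at most $C(r/\rho)^2$ of the relevant balls in expectation. By the strong Markov property, it visits more than $t(r/\rho)^2$ of them with probability at most $Ce^{-ct}$.

Take $t=Mr^{-\theta/2}$ and sum over $x,r,\rho$. The total probability tends to zero as $M\to\infty$. Off the exceptional set, these $O(\log(1/r))$ scales contribute at most $CMr^{2-\theta}$. This proves (7.3). ∎

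Call a bridge $\eta\subset B(0,5/2)$ from $R_2$ to $R_1$ **$M$-sparse** if, for every dyadic $\rho\in[\delta,1]$, at most $M\rho^{-4\theta}$ points of $\mathcal N(\rho)$ are both within $\rho$ of $\eta$ and within $10\rho$ of $\lambda^1$.

**Lemma 7.2.** *The bridges in $B(0,5/2)$ from $R_2$ to $R_1$ that are not $M$-sparse have weight $o(1)/\delta$ as $M\to\infty$, uniformly in $\delta$ and $R$.*

*Proof.* For large $M$, only small $\rho$ matter. By (2.3), the excursions from $R_2$ that leave its $1/10$-neighbourhood have mass at most $C/\delta$. They have not yet come near $\lambda^1$ at that time, and they continue as SRW stopped on $R$.

Whenever this walk is in $B(0,5/2)$ and within $\rho$ of one of the net points in question, it is within $16\rho$ of $\lambda^1$. It is then stopped with probability at least $1/2$ before travelling distance $(16\rho)^{1-\theta}$. Meanwhile it approaches only $O(\rho^{-3\theta})$ net points. The count therefore exceeds $M\rho^{-4\theta}$ with probability at most $C\exp(-cM\rho^{-\theta})$. Sum over $\rho$. ∎

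*Proof of Proposition 6.1.* Fix a large $M$. In each case we define a family of **candidates**. A candidate is a graph contained in $B(0,5/2)$, with one or two marked edges and a position.

- $D=2$: a tripod with centre in $B(0,1)$, whose $i$th arm ends in $R_i$, and in which arm $1$ forms an $M$-thin bridge with each of the other arms. The first edges of arms $2$ and $3$ are marked. The position is the centre.
- $D=1$: an $M$-sparse bridge from $R_2$ to $R_1$. Its last edge is marked. The position is its endpoint in $R_1$.
- $D=1+\beta$: an $M$-thin bridge from $R_1$ to $R_2$, with one marked edge in $B(0,1)$. The position is the first endpoint of that edge.

Deleting the marked edges leaves a union $\varphi$ of branches, with the same non-root vertices. The candidate is **realized** if $\varphi\subset F_R$. By (2.2), the probability of this is the weight of the candidate. By (6.2), the position of a realized candidate is a $D$-witness. Boundedly many realized candidates share a position.

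Let $\nu$ put mass $\delta^D$ at the position of each realized candidate. Lemmas 6.2, 7.1 and 7.2 give, for large $M$,
$$
\mathbf E\,\nu(\mathbb R^3)\ge c.\tag{7.4}
$$
For $D=2$ we also use Lemma 2.1 here. It shows that the tripods in which a specified pair of arms is not thin have weight $o(1)\delta^{-2}$.

We claim that for each candidate, each possible position $x$, and each $r\in[\delta,1/10]$,
$$
\mathbf E\bigl[\nu(B(x,r))\bigm|\varphi\subset F_R\bigr]\le Cr^{D-4\theta}.\tag{7.5}
$$
Under this conditioning, the rest of the forest is $F_{R\cup\varphi}$. Write $h(v):=\delta+\min\{\operatorname{dist}(v,\varphi),1/8\}$. In the two cases involving thin bridges, $h$ satisfies (7.1) with $CM$ in place of $M$.

*The case $D=2$.* Take a Whitney cover of $B(x,r)$ by balls $B(v,\rho)\subset B(x,2r)$ of bounded overlap. We choose $\rho$ comparable to $\min\{h(v),r\}$, so that $B(v,2\rho)$ misses $R\cup\varphi$ unless $\rho\le C\delta$.

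Consider a realized candidate centred in a ball that does miss these roots, and stop its arms when they reach $R\cup\varphi$. We obtain a tripod for $R\cup\varphi$ that is realized in $F_{R\cup\varphi}$. By (2.2) and Lemma 2.1, the expected number of such candidates is at most $C(\rho/\delta)^2$. The same bound is trivial when $\rho\le C\delta$. Hence the left side of (7.5) is at most
$$
C\sum_{\text{balls}}\rho^2\le C\delta^3\sum_{v\in B(x,2r)}\Bigl(\frac1{h(v)}+\frac1r\Bigr)\le Cr^{2-\theta}.
$$

*The case $D=1+\beta$.* The ends of a marked edge of a realized candidate have different roots. By (2.4), for an edge at $v$ this has conditional probability at most $C(\delta/h(v))^\alpha$. Since $1+\beta+\alpha=3$, Hölder's inequality bounds the left side of (7.5) by
$$
C\delta^3\sum_{v\in B(x,r)}h(v)^{-\alpha}\le C\,r^{(2-\theta)\alpha}\,r^{3(1-\alpha)}\le Cr^{1+\beta-\theta}.
$$

*The case $D=1$.* By Wilson's algorithm, the expected number of realized candidates with position in $B(x,r)$ is at most the mass of the excursions, for the roots $R\cup\varphi$, from $R_1\cap B(x,r)$ to $R_2\cup\varphi$. Those that leave $B(x,2r)$ have mass at most $Cr/\delta$, by (2.3). The others end in $\varphi\cap B(x,2r)$.

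Cover $\varphi\cap B(x,2r)$ by balls $B(v,\rho)$ that meet $\varphi$, with $\rho\le2r$ dyadic and $v\in\mathcal N(\rho)$. We can arrange that $\operatorname{dist}(v,\lambda^1)\le10\rho$, and that either $B(v,2\rho)$ misses $\lambda^1$ or $\rho\le2\delta$. By reversal and (2.3), the excursions ending in one such ball have mass at most $C\rho/\delta$. By sparseness, there are at most $M\rho^{-4\theta}$ balls of radius $\rho$. The left side of (7.5) is therefore at most
$$Cr+C\sum_{\rho\le2r}\rho^{1-4\theta}\le Cr^{1-4\theta}.$$

This proves (7.5). Let $I$ be the double integral in (6.1). Sum (7.5) over dyadic distances from the position of the candidate, and then over candidates. Since $s<D-4\theta$, we get
$$\mathbf E I\le C\,\mathbf E\,\nu(\mathbb R^3).$$
Also $\nu(\mathbb R^3)^2\le CI$. Hence $\mathbf E\,\nu(\mathbb R^3)\le C$, and both $\mathbf EI$ and $\mathbf E\,\nu(\mathbb R^3)^2$ are bounded. Now (7.4), the Paley–Zygmund inequality and Markov's inequality give (6.1) with probability bounded below. ∎

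## 8. Passing to the scaling limit

Couple the trees along the given sequence of meshes so that $\mathfrak T_\delta\to\mathfrak T$ a.s. Each $(x,\omega)\in\mathfrak T$ is then a limit of discrete pairs, and each limit point of discrete pairs belongs to $\mathfrak T$.

*Proof of Theorem 1.1.* We begin with the upper bounds. Fix $d$ and $\Lambda$. Let $Z$ be the set of $x\in B(0,\Lambda-1)$ that have $k$ paths at mutual Hausdorff distance more than $d$.

If two vertices are joined by the tree inside a ball of radius $d/4$, their branches are at Hausdorff distance at most $d/2$. So for each $x\in Z$ and all small $\delta$, the event $\mathcal A_k(y,\epsilon,d/4)$ holds at a point $y\in\mathcal N(\epsilon/2)$ within distance $\epsilon$ of $x$.

Apply this to the points of a $10\epsilon$-separated subset of $Z$. By Proposition 4.1 and Fatou's lemma, the size of every such subset is bounded by a random variable of mean at most $C\epsilon^{\xi_k-3}$. Let $\epsilon\to0$ along powers of two and use the Borel–Cantelli lemma. We find that a.s. $\dim Z\le3-\xi_k$, and that $Z$ is empty if $\xi_k>3$.

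Countably many choices of $d$ and $\Lambda$ exhaust $\{m\ge k\}$. This gives the upper bounds in parts 1 and 3, and the last two assertions of the theorem. The same argument with Proposition 5.1 gives the upper bound in part 2.

For the lower bounds, fix a ball $O$, one of the three values of $D$, and $s<D$. Choose distinct points $y_1,\dots,y_n\in O$ and a small $r>0$. Let $\mathcal S_j$ be the event that a measure as in Proposition 6.1 exists after we move the origin to the vertex nearest $y_j$ and rescale by $1/r$. This event is determined by the branches of the vertices in $B(y_j,3r)$.

Reveal these branches for $j=1,\dots,n$ in turn. Apply Theorem 3.2 with exponent $1/10$ and $\epsilon$ comparable to $r$. With overwhelming probability, outside a small neighbourhood of $y_i$, the branches from $B(y_i,3r)$ lie in $O(r^{-3/10})$ net branches. Each of these hits $B(y_j,9r)$, for $j\ne i$, with probability $O(r)$. So with probability tending to one as $r\to0$, the branches revealed before step $j$ avoid $B(y_j,9r)$ for every $j$.

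Proposition 6.1 now gives
$$
\limsup_{\delta\to0}\mathbf P[\text{no $\mathcal S_j$ occurs}]\le(1-c)^n+o(1),
$$
where $o(1)\to0$ as $r\to0$ with $n$ fixed. Thus, with probability as close to one as we wish, some fixed $\mathcal S_j$ occurs for infinitely many meshes of the sequence.

On this event, take a weak limit of the corresponding measures. It is nonzero and has finite $s$-energy, so its support has dimension at least $s$. Every point $x$ of the support is a limit of witnesses.

We continue in the rescaled coordinates. A Hausdorff limit of branches with direction $i$ meets the sphere of radius $3$, and does so only in $\overline{\mathcal C_i}$. Different directions therefore give different paths. It follows that $m(x)\ge3$ when $D=2$, and $m(x)\ge2$ in the other two cases.

When $D=1$, the point $x$ also lies on a limit of $\gamma_{z_1}$. So it belongs to the trunk unless $x=2e_1$, and removing one point does not affect the dimension. Finally, let $s\uparrow D$ and let $O$ run through a countable base. ∎

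*Proof of Theorem 1.2.* Use the construction above with $D=1$, in the rescaled coordinates. By Proposition 4.1 with $k=2$, all vertices of $B(0,3)$ are joined inside $B(0,\Lambda)$ with probability tending to one as $\Lambda\to\infty$, uniformly in $\delta$. We may therefore require this as well, along infinitely many meshes, at an arbitrarily small cost in probability.

Take a limit $x\ne2e_1$ of witnesses, so that $x\in\mathsf{trunk}$. The two discrete branches of a witness merge inside $B(0,\Lambda)$. They merge outside $B(0,4)$, since they have different directions. Stop them where they merge and pass to a further subsequence.

We obtain two continua $\omega_1,\omega_2\subset\mathsf{trunk}$. Both contain $x$, and both contain a point $p$ with $|p|\ge4$. They have no common point on the sphere of radius $3$.

Connected subsets of a topological tree are arcwise connected [Bow99]. If the trunk were a topological tree, each $\omega_i$ would contain an arc from $x$ to $p$. Both arcs cross that sphere, so they would be different, which is a contradiction. ∎

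## 9. Speculations about higher multiplicities

Nothing in this section is proved. We expect $\{m\ge4\}$ to have positive dimension, and the bound $m\le9$ to be far from sharp. Our method reaches three arms because a tree with three leaves has a single branch point. A tree with four leaves typically has two, and counting such trees does not count the places where four arms meet.

We also expect the contact measures of Section 7 to have limits that agree, up to constants, with Minkowski contents of the sets in Theorem 1.1. For the triple points and the exposed trunk points, these would be natural measures whose scaling dimensions are exactly $2$ and $1$.
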